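\documentclass[11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\aff}{aff}

\title[The homotopy problem for pseudoplanes]{PSPACE-completeness of the homotopy problem for arrangements of pseudoplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two simple arrangements of pseudolines of the same size are related by a sequence of mutations. We show that in dimension three, deciding whether two simple arrangements are so related is PSPACE-complete, and that two related arrangements of $n$ pseudoplanes may be $2^{n^{\Omega(1)}}$ mutations apart. Both statements hold for uniform oriented matroids of every fixed rank $r\geq4$. They rest on a freezing theorem: to any simple arrangement of planes one can add polynomially many pseudoplanes so that no sequence of mutations ever alters it.

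\medskip
\noindent{\bf Keywords.} Oriented matroids, chirotopes, pseudoplane arrangements, mutations, reconfiguration.
\end{abstract}

\maketitle

\section{Introduction}

We recall the notion of mutation and what is known about mutation graphs, then state our results and outline their proofs.

\subsection{Chirotopes and mutations}
All chirotopes in this paper are uniform. We refer to~\cite{BLSWZ} for background.
\begin{enumerate}
\item A {\it chirotope of rank $r$} on a finite set $E$ is an alternating map $\chi$ from the $r$-tuples of distinct elements of $E$ to $\{+1,-1\}$ with the following property: for every $(r-2)$-tuple $\lambda$, the {\it contraction} $(x,y)\mapsto\chi(\lambda,x,y)$ is the sign of the determinant on some family of vectors of the plane. This is the three-term Grassmann--Pl\"ucker axiom~\cite[Theorem~3.6.2]{BLSWZ}.
\item Chirotopes of rank $r$ encode the simple indexed arrangements of oriented pseudohyperplanes in dimension $r-1$~\cite{FL}. Rank $3$ is the case of pseudolines and rank $4$ that of pseudoplanes. A chirotope is {\it realizable} if it is the sign of the determinant on a family of vectors of $\R^r$.
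\item A {\it mutation} passes from a chirotope to another one that differs from it on exactly one $r$-set. Geometrically, it turns a simplicial cell inside out~\cite{RS}.
\item The {\it mutation graph} $\G(r,n)$ has the chirotopes of rank $r$ on $\{1,\dots,n\}$ as vertices and the mutations as edges. Two chirotopes in the same component are called {\it homotopic}.
\end{enumerate}

Ringel's homotopy theorem~\cite{Ri} says that $\G(3,n)$ is connected; see~\cite{KM} for the indexed and oriented form. Habert and Pocchiola~\cite{HP} extended it to arrangements of double pseudolines. They derived from this extension their representation theorem and their local characterization of chirotopes of convex bodies, and they used it to enumerate small arrangements. Their paper ends by asking for a theory in higher dimensions.

There, Cordovil and Las Vergnas conjectured that mutation graphs remain connected (see~\cite{RS}). Realizable chirotopes are homotopic to one another~\cite{RS}, and the conjecture holds for $n\leq9$~\cite{KM}. On the other hand, Richter-Gebert~\cite{RG} found an arrangement in which one pseudoplane takes part in no mutation, and Liu~\cite{Liu} found a realizable oriented matroid whose liftings are not connected by mutations. The conjecture was recently disproved by Gu and Knauer~\cite{GK}, who showed that the mutation graph is disconnected for infinitely many $r$ and $n$. Marc~\cite{Ma} proved that computing distances in mutation graphs is NP-hard.

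These results leave room for a weaker form of Ringel's theorem. The homotopy classes might be described by computable invariants, and homotopic arrangements might always be joined by short sequences. We show that this fails as soon as one leaves the plane.

\subsection{Main results}
A chirotope is given by the list of its $\binom nr$ signs.

\begin{theorem}\label{main}
For every fixed $r\geq4$, deciding whether two chirotopes of rank $r$ are homotopic is PSPACE-complete. So is deciding whether they are homotopic up to reorientation and global sign.
\end{theorem}

By Ringel's theorem the bound on the rank is optimal. Unless NP $=$ PSPACE, neither homotopy nor its absence has certificates that can be checked in polynomial time. The next statement is unconditional.

\begin{theorem}\label{distance}
For every $r\geq4$ there is $c>0$ such that, for all large $n$, some component of $\G(r,n)$ has diameter at least $2^{n^c}$.
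\end{theorem}

The construction behind both theorems also gives the following.

\begin{theorem}[Freezing Theorem]\label{freezing}
Every realizable chirotope $\chi$ of rank $4$ on $n$ elements is the restriction of a chirotope $\widehat\chi$ of rank $4$ on $O(n^4)$ elements such that every chirotope homotopic to $\widehat\chi$ also restricts to $\chi$.
\end{theorem}

The proofs have three steps.

First, we take a graph drawn generically in $\R^4$ and regard its edges as vectors. We perturb this degenerate configuration into a chirotope by choosing, for each triangle of the graph, a half-space with the triangle on its boundary. These choices are subject to one not-all-equal condition for each $4$-clique. Rotating a half-space is a sequence of mutations.

Second, we construct one finite graph with half-spaces in which each sign of a certain family is forced by other signs of the same family. No sign of the family can be the first to change. An affine copy of this graph can be attached to any four independent vectors, and it freezes the sign of their determinant.

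Third, once the unperturbed configuration is frozen, mutations can do no more than rotate half-spaces. We use these rotations to simulate walks on the satisfying assignments of a Boolean formula.

Some of the ideas have earlier sources. The six edges of a $4$-clique form the braid arrangement. Its eight perturbations that we call odd, and the observation that in each of them three triple lines obstruct the fourth, are due to Liu~\cite{Liu}. The device that removes unwanted cliques in Lemma~\ref{model} is that of Hodkinson and Otto~\cite{HO}. The wires of Section~\ref{simulation} are in the spirit of the constraint logic of Hearn and Demaine~\cite{HD}. Apart from basic facts on chirotopes and on polynomial space, the only result we use without proof is Theorem~\ref{sat} below, on satisfiability.

\subsection{Organization of the paper}
Section~\ref{sweep} contains general facts on mutations and the reduction to rank $4$. Section~\ref{frameworks} associates chirotopes with systems of half-spaces. In Section~\ref{lock} we prove Theorem~\ref{freezing}, and in Section~\ref{simulation} Theorems~\ref{main} and~\ref{distance}. Section~\ref{conclusion} lists open problems.

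\section{Blocking, sweeping and lifting}\label{sweep}

\subsection{Locked families}
Let $\chi$ be a chirotope of rank $r$ and $B$ an ordered $r$-set. For $x\in B$ and $p\notin B$, let $t(x,p)$ be the value of $\chi$ on $B$ with $x$ replaced by $p$. We say that $B$ is {\it blocked} by the {\it rows} $x,y\in B$ and the {\it columns} $p,q\notin B$ if
\[
t(x,p)\,t(x,q)\,t(y,p)\,t(y,q)=-1 .
\]
The four $r$-sets in this product are the {\it supports}. In a planar realization of the contraction by $B\setminus\{x,y\}$, the condition says that the lines of $p$ and $q$ separate those of $x$ and $y$. One can move $x$ past $y$, and past nothing else, exactly when there are no such $p,q$. No other contractions involve $B$. Hence {\it the sign of $B$ can be mutated if and only if $B$ is not blocked}.

A family of $r$-sets is {\it locked} in $\chi$ if each of its members is blocked with all four supports in the family.

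\begin{lemma}\label{locked}
Every chirotope homotopic to $\chi$ agrees with $\chi$ on every family that is locked in $\chi$.
\end{lemma}
\begin{proof}
Otherwise some member of the family is the first to be mutated. At that moment its supports still have their original signs, so it is blocked.
\end{proof}

\subsection{The sweeping lemma}

\begin{lemma}[Sweeping Lemma]\label{sweeping}
Two chirotopes of rank $r$ that differ only on $r$-sets containing a fixed $(r-1)$-set $C$ are homotopic.
\end{lemma}
\begin{proof}
Let $X\neq\emptyset$ be the set of $x$ such that the chirotopes $\chi,\chi'$ differ on $C\cup\{x\}$. By induction on $|X|$, it suffices to find $x\in X$ such that $C\cup\{x\}$ is not blocked in $\chi$.

Fix $c_0\in C$. The contractions of $\chi$ and $\chi'$ by $C\setminus\{c_0\}$ can be realized by the same planar vectors, except for the vector of $c_0$. Move this vector from its first position to its second along a generic, nearly straight path. It crosses exactly the lines of the elements of $X$. Let $x$ be the first one crossed. Then, for $B=C\cup\{x\}$, the rows $t(x,\cdot)$ and $t(c_0,\cdot)$ are equal up to sign.

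For $c\in C\setminus\{c_0\}$, the contractions of $\chi$ and $\chi'$ by $B\setminus\{c,c_0\}$ differ on the pair $\{c,c_0\}$ only. So the rows $t(c,\cdot)$ and $t(c_0,\cdot)$ are also equal up to sign. Thus all rows are equal up to sign and $B$ is not blocked.
\end{proof}

\subsection{Raising the rank}
Order $E$ linearly, add a new least element $\infty$, and put
\[
\chi^+(e_0,e_1,\dots,e_r)=\chi(e_1,\dots,e_r)\qquad\text{for } e_0<e_1<\dots<e_r .
\]
This is a union in the sense of Lawrence and Weinberg~\cite{LW}.

\begin{lemma}\label{lifting}
The map $\chi^+$ is a chirotope of rank $r+1$. If $\chi$ and $\psi$ are homotopic, so are $\chi^+$ and $\psi^+$. Conversely, a path from $\chi^+$ to $\psi^+$ yields a path from $\chi$ to $\psi$ that is no longer. The converse also holds up to reorientation and global sign.
\end{lemma}
\begin{proof}
Contract $\chi^+$ by a tuple $(m,\mu)$ whose least element is $m$. For $x,y>m$ we get $\chi(\mu,x,y)$. For $x<m<y$ we get $-\chi(\mu,m,y)$. For $x<y<m$ we get a sign that depends on $y$ only. So we may realize the contraction of $\chi$ by $\mu$, and then insert the elements $y<m$ in increasing order, close to the negative of the vector of $m$, each on the prescribed side of all the previous ones. This proves the first claim.

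A mutation of $\chi$ at $B$ changes $\chi^+$ only on sets containing $B$, so Lemma~\ref{sweeping} gives the second claim. For the converse, note that $\chi=\chi^+(\infty,\cdot)$ and that fixing a first argument turns a mutation into a mutation or into no change.
\end{proof}

From now on the rank is $4$.

\section{Systems of half-spaces}\label{frameworks}

\subsection{Frameworks}
A {\it framework} is a finite family of graphs whose vertices are points of $\R^4$, together with a set of {\it elements}, built by steps of two kinds.
\begin{enumerate}
\item[(V)] Add a vertex $v$ to one of the graphs, possibly a new one, and join it to some of the earlier vertices of that graph. Each new edge is a new element. The point $v$ must avoid every subspace $p+W$, where $p$ is an earlier vertex and $W\neq\R^4$ is spanned by differences of earlier vertices.
\item[(S)] Choose four linearly independent elements $e_1,\dots,e_4$. Start a new graph with a star whose center is a point $o$ and whose leaves are $o+t_ie_i$. The $t_i>0$ are chosen so that no difference of two leaves is parallel to an element. The edges of the star are identified with the $e_i$, and no element is created.
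\end{enumerate}
We write $uv$ both for an oriented edge and for the vector $v-u$. Each element has a fixed reference vector, and reversing an edge changes the sign of a chirotope. A {\it triangle} or a {\it tetrahedron} is a clique of size $3$ or $4$ in one of the graphs. A vertex $z$ is an {\it apex} of a triangle $T$ if $T\cup\{z\}$ is a tetrahedron. A {\it flat} is a three-dimensional linear subspace spanned by elements.

\begin{lemma}\label{generic}
In a framework:
\begin{enumerate}
\item any five or fewer vertices of one graph are affinely independent;
\item any three or fewer elements are linearly independent, unless they are the edges of a triangle;
\item a flat contains at most six elements, and the relations $uv+vw+wu=0$ given by its triangles are linearly independent, unless its elements are the edges of a tetrahedron.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate. Moreover, the difference of two vertices of one graph is parallel to an element only if this element joins them. Indeed, whichever of the two appeared later was chosen to avoid this, and if they appeared together then (1) applies.

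Let $X$ be a set of elements and $v$ the last vertex that created one of them. Let $vx_1,\dots,vx_k$ be the elements of $X$ that $v$ created. Let $W$ be spanned by the other elements of $X$ and the differences $x_i-x_1$. By (V), either $W=\R^4$ or $X$ has rank $\dim W+1$. Part (2) follows by induction from this and the previous paragraph.

Two triangles never share two elements, because the leaves of a star (S) are never joined. So a two-dimensional subspace contains at most three elements.

Now let $X$ be the set of elements of a flat. Then $\dim W=2$. Hence $k\leq3$ by (1), and $X$ has at most three older elements, forming at most one triangle. The other triangles of $X$ have the form $vx_ix_j$. In a linear dependence among the relations, the coefficients of the edges $vx_i$ must cancel. This requires all three triangles $vx_ix_j$, and then $X$ is the edge set of a tetrahedron.
\end{proof}

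\subsection{The chirotopes of a system}
A {\it system} assigns to each triangle $T$ a linear form $\varphi_T$ on $\R^4$ that vanishes on the edges of $T$ and on no other element. We think of it as the half-space $\{z:\varphi_T(z-u)>0\}$, where $u\in T$. For an apex $z$ we put $s(T,z)=\sign\varphi_T(z-u)$. A tetrahedron $K$ thus has four signs $s(K\setminus\{z\},z)$.
\begin{enumerate}
\item $K$ is {\it admissible} if its four signs are not all equal. The system is admissible if all tetrahedra are.
\item $K$ is {\it odd} if exactly three of its signs are equal. The face carrying the fourth sign is {\it exceptional}, and the other three faces are {\it ordinary}.
\end{enumerate}

\begin{proposition}\label{construction}
With every admissible system are associated chirotopes $\chi$ on the set of elements such that:
\begin{enumerate}
\item $\chi$ is the sign of the determinant on linearly independent quadruples;
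\item $\chi(uv,uw,x,vw)=\sign\varphi_{uvw}(x)$ for every triangle $uvw$ and every other element $x$;
\item in an odd tetrahedron, the three $4$-cycles and the three sets formed by the exceptional face and one more edge are blocked, with supports among the edges of the tetrahedron.
\end{enumerate}
\end{proposition}

The expression $\chi(uv,uw,x,vw)$ is invariant under permutations of $u,v,w$, for any chirotope. For a tetrahedron $abcd$, write $\langle x,y\rangle=\chi(ab,cd,x,y)$. Rearranging the arguments turns (2) into
\begin{equation}\label{cycle}
\begin{aligned}
s(acd,b)&=\langle ac,ad\rangle, & s(abd,c)&=\langle ad,bd\rangle,\\
s(bcd,a)&=\langle bd,bc\rangle, & s(abc,d)&=\langle bc,ac\rangle .
\end{aligned}
\end{equation}

\begin{proof}
For each flat $H$ fix a vector $n_H\notin H$. Given real numbers $y_H(e)$ for the elements $e$ of $H$, perturb $e$ to $e+\varepsilon y_H(e)n_H$. For a quadruple spanning $H$, let $D$ be the derivative of its determinant at $\varepsilon=0$. It is a nonzero multiple of the value of $y_H$ on the unique linear relation among the four elements.

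Fix two elements $e,f$ of $H$, and let bars denote images in the plane $\R^4/\operatorname{span}(e,f)$. By multilinearity there are numbers $\tilde y(x)$ such that, for $x,x'$ in $H$, the value $D(e,f,x,x')$ is the derivative of the planar determinant of
\begin{equation}\label{planar}
\bar x+\varepsilon\tilde y(x)\bar n_H\quad\text{and}\quad \bar x'+\varepsilon\tilde y(x')\bar n_H .
\end{equation}
In particular $D(e,f,x,x'')=D(e,f,x,x')+D(e,f,x',x'')$ if $\bar x=\bar x'=\bar x''$.

We choose $y_H$ so that all the $D$ are nonzero and $D(uv,uw,x,vw)$ has the sign of $\varphi_{uvw}(x)$. For each triangle of $H$ this is one strict inequality, on the number $y_H(uv)+y_H(vw)+y_H(wu)$. By Lemma~\ref{generic} these inequalities are independent, unless $H$ is spanned by a tetrahedron $abcd$. In that case let $q_b,q_c,q_a,q_d$ be the values of $D$ on the four quadruples of~\eqref{cycle}. The edges $ac,ad,bd,bc$ have the same image modulo $ab,cd$, so
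\[
q_a+q_b+q_c+q_d=0 .
\]
This is the only relation among the $q$'s. So the inequalities have a solution precisely when the tetrahedron is admissible.

Define $\chi$ as the sign of the determinant when the latter is nonzero, and as the sign of $D$ otherwise. To realize the contraction by $e,f$, start with the vectors $\bar x$. Two nonzero ones are parallel exactly when they lie in the same flat $H$ through $e,f$. We separate these by the perturbation~\eqref{planar}, with $\varepsilon$ small. At most one vector is zero, that of the third edge of a triangle $T$ containing $e,f$. We replace it by the planar vector that represents the form $\varphi_T$. Thus $\chi$ is a chirotope, and it satisfies (1) and (2).

Suppose that $abcd$ is odd. The product of the four signs~\eqref{cycle} is $-1$. Hence the $4$-cycle $\{ab,cd,ac,bd\}$ is blocked by the rows $ac,bd$ and the columns $ad,bc$. By symmetry all three $4$-cycles are blocked.

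Let $abc$ be the exceptional face. We claim that $\{ab,ad,ac,bc\}$ is blocked by the rows $ac,bc$ and the columns $bd,dc$. By (2), $\chi(ab,ad,ac,bd)=\chi(ab,ad,bc,bd)$. On the other hand,
\[
D(ab,ad,ac,dc)=q_b,\qquad D(ab,ad,bc,dc)=q_d+q_b=-(q_a+q_c),
\]
and these have opposite signs because $q_a,q_b,q_c$ have the same sign. The other two sets are symmetric to this one.
\end{proof}

\begin{proposition}\label{rotation}
If the signs $s(T,z)$ of two admissible systems differ for at most one pair $(T,z)$, then any chirotopes associated with the two systems are homotopic.
\end{proposition}
\begin{proof}
For a fixed system, the inequalities on $y_H$ define an open convex cone. The remaining conditions exclude one hyperplane for each minimal dependent set of four elements. Along a generic segment in the cone these hyperplanes are crossed one at a time, and each crossing is a mutation. So all chirotopes associated with one system are homotopic.

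Now move the forms $\varphi_T$ from the first system to the second, one triangle at a time, along segments. After a slight perturbation of the endpoints we may assume that these segments avoid the zero form. The signs $s(T,z)$ are always those of one of the two systems, except at finitely many moments. Moreover, the requirements on the $y_H$ change only when $\varphi_T$ vanishes on a flat $H$ containing $T$, and this happens for one flat at a time. At such a moment one inequality on $y_H$ is reversed.

The inequalities have solutions both before and after. By convexity there is a $y_H$ that satisfies all the other inequalities and vanishes on the relation of $T$. We can take it off all the other hyperplanes. Two nearby choices, on either side of the hyperplane of $T$, give chirotopes that differ only on quadruples containing the three edges of $T$. They are homotopic by Lemma~\ref{sweeping}.
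\end{proof}

\section{Freezing theorem}\label{lock}

In this section we construct a fixed graph $Z$ that carries a locked family. We first choose a finite set of points, called {\it colors}, near which its vertices will lie. We then build the graph, and finally the family. We write
\[
[a,b,c,d,e]=\sign\det(b-a,\,c-a,\,d-a,\,e-a).
\]

\subsection{Colors}
Given $\eta>0$, a sequence of points is {\it fat} if each is at distance at least $\eta$ from the affine hull of the preceding ones. A set is fat if it has a fat ordering. Subsets of fat sets are fat.

We write $(u;x,y,a,b)$ for a star with center $u$ on five affinely independent points. A {\it cut} of this star at $x,y$ is a pair of points that lie strictly on opposite sides of $\aff(u,y,a,b)$ and strictly on the same side of $\aff(u,x,a,b)$. The four {\it offspring} of the cut are the stars obtained by replacing $x$ or $y$ by one of these two points. Suppose that all the edges involved are elements of a framework. Then the star is blocked by the rows $ux,uy$ and the two edges from $u$ to the cut, and the supports are the offspring.

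A {\it descent} of a star $(u;z_1,z_2,z_3,z_4)$ consists of
\begin{enumerate}
\item a cut at $z_1,z_2$;
\item for each of its $4$ offspring $(u;v,z_i,z_3,z_4)$, a cut at $z_3,z_4$;
\item for each of the $16$ resulting offspring $(u;v,v',z_i,z_j)$, a cut at $z_i,z_j$.
\end{enumerate}
In each branch we require, for $h\in\{v,v'\}$, that $(u,z_k,h)$ be fat for all $k$. We also require that $(u,z,h,w)$ be fat for $z\in\{z_i,z_j\}$ and for both points $w$ of the third cut. There are $128$ such {\it terminal quadruples} $(u,z,h,w)$.

\begin{lemma}\label{colors}
There exist $\eta>0$, a finite set of colors in the ball of radius $3$, any five of them affinely independent, and a set of segments in the unit ball whose endpoints are colors, called beacons, such that:
\begin{enumerate}
\item given any $128$ affine hyperplanes, some beacon is at distance at least $\eta$ from all of them;
\item every star $(u;z_1,\dots,z_4)$ on a fat set of colors with $|z_4|\leq1$ has a descent made of colors, and there is at least one such star.
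\end{enumerate}
\end{lemma}
\begin{proof}
Take $513$ points in general position in the open unit ball. For $\eta$ small, no hyperplane is within $2\eta$ of five of them. Short generic segments at these points then satisfy (1). We take $\eta$ so small that some five of the endpoints form a fat set. We also require that every unit ball of $\R^3$ contain an open set of points at distance more than $\eta$ from any four given planes.

Consider a star $(u;x,y,a,b)$ and four affine subspaces of dimension at most $2$. In the hyperplane $\aff(u,y,a,b)$ we can choose a point at distance less than $1$ from $a$, at distance more than $\eta$ from the four subspaces, and off $\aff(u,x,a,b)$. Displacing it slightly to both sides of the hyperplane gives a cut at $x,y$ with the same distance properties.

Let $(u;z_1,\dots,z_4)$ be a star on a fat set in the closed ball of radius $3$, with $|z_4|\leq1$. We apply the previous paragraph three times. The first cut is taken within distance $1$ of $z_4$, and the second cuts within distance $1$ of $v$, all away from the four lines $\aff(u,z_k)$. The third cuts are taken within distance $1$ of $v$, away from the four planes $\aff(u,z,h)$. This gives a descent in the open ball of radius $3$.

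All conditions on the new points are strict inequalities, so they survive small perturbations of these points and of the star. The stars under consideration form a compact set. Hence every sufficiently dense subset of the ball contains a descent for each of them. We take for the colors such a subset that is finite, is in general position and includes the endpoints of the beacons.
\end{proof}

A {\it pattern} of a triple of colors is the sign function, on the remaining colors, of a half-space whose boundary contains the triple and no other color. The signs of a pattern at any two colors can be prescribed.

Fix a generic interior point $m$ on each beacon. If $a,b,c$ are not endpoints of the beacon, then $x\mapsto\pm[a,b,c,x,m]$ are patterns. We say that they are {\it pinned} to the beacon. They take opposite signs at its two endpoints.

\subsection{A graph with an extension property}
We consider vertices that have a color and a {\it label} in $\{1,\dots,6\}$. Each triple of vertices with distinct colors will carry a pattern of these colors. A quadruple with distinct colors then has four signs, so it makes sense to call it admissible or odd.

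\begin{lemma}\label{model}
There is a finite graph $Z$, with colors, labels and patterns, such that:
\begin{enumerate}
\item adjacent vertices have different colors and different labels, and every tetrahedron is admissible;
\item let $S$ be a set of at most five vertices with distinct colors. Prescribe, for a new vertex, a color and a label that do not occur in $S$, and the patterns of its triples with two vertices of $S$. Assume that it forms an admissible quadruple with any three vertices of $S$ that have distinct labels. Then $Z$ has a vertex with these data that is adjacent to all of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $q$ and, for each triple of colors, a surjection from $\mathbb Z/q$ onto the set of its patterns. A {\it prevertex} consists of a color, a label, and a function from pairs of colors to $\mathbb Z/q$. To find the pattern of three prevertices with distinct colors, evaluate the function of each at the colors of the other two, add the three values, and apply the surjection. By the choice of its function, a new prevertex can give its triples with two members of $S$ any prescribed patterns.

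Call two prevertices {\it compatible} if their colors and their labels differ. Call a quadruple {\it bad} if it is pairwise compatible and not admissible. A vertex of $Z$ is a prevertex together with a map $\omega$ from the bad quadruples containing it to $\{1,2,3\}$. Two vertices are adjacent if their prevertices are compatible and their maps $\omega$ differ on every bad quadruple that contains both. A tetrahedron over a bad quadruple would need four distinct values, which proves (1).

In (2), choose the new prevertex as above. By assumption, a bad quadruple containing it contains at most two prevertices of $S$. So at least one value of $\omega$ remains available for that quadruple.
\end{proof}

We use the same letter for a vertex and its color. A {\it copy} of $Z$ in a framework is obtained by moving each vertex to a point close to its color, applying an invertible affine map, and giving each triangle a half-space that induces its pattern. Here ``close'' means within a fixed distance, so small that such half-spaces exist and that five vertices with distinct colors have the orientation of their colors.

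\subsection{The locked family}
A tetrahedron of $Z$ is {\it good} if its colors form a fat set, it is odd, and each ordinary face is pinned to a beacon at distance at least $\eta$ from the affine hull of the tetrahedron. A star of four edges of $Z$ is {\it good} if its five colors form a fat set and one of its leaves has norm at most $1$.

\begin{proposition}\label{lockprop}
Suppose that a framework with an admissible system contains a copy of $Z$. In every associated chirotope there is a locked family $\B$ that contains all good stars and all quadruples of edges of good tetrahedra of the copy.
\end{proposition}
\begin{proof}
The family consists of these quadruples and of the stars that occur in Step 3. An affine map of negative determinant changes the signs of all independent quadruples. Each blocking below involves an even number of these, so we may compute with the colors.

\smallskip
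{\it Step 1: guards.} Let $F$ be an ordinary face of a good tetrahedron $F\cup\{z\}$, and let $h$ be an endpoint of its beacon. The set $F\cup\{h\}$ is fat. Choose a beacon at distance at least $\eta$ from its affine hull. By Lemma~\ref{model} there is a vertex of color $h$, adjacent to $F$, whose three new faces are pinned to this beacon and have signs opposite to $s(F,h)$. The resulting tetrahedron is good, and its exceptional face is $F$. The two endpoints give two such vertices $h^+,h^-$, which we call {\it guards} of $F$.

\smallskip
{\it Step 2: good tetrahedra.} By Proposition~\ref{construction}(3), it remains to block the quadruple formed by an ordinary face $F=tab$ and an edge $tz$ to its apex. Take the rows $ab,tz$ and the columns $th^+,th^-$. The two signs
\[
\chi(ta,tb,th^\pm,ab)=s(F,h^\pm)
\]
are opposite, because $F$ is pinned. The two signs
\[
\chi(ta,tb,tz,th^\pm)=[t,a,b,z,h^\pm]
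\]
are equal, because the beacon misses $\aff(F,z)$. So the quadruple is blocked. Two supports lie in the good tetrahedra $F\cup\{h^\pm\}$. The other two are the stars $(t;a,b,z,h^\pm)$, which are good.

\smallskip
{\it Step 3: good stars.} Let $(u;z_1,\dots,z_4)$ be good, with $|z_4|\leq1$. Take a descent of its colors, and a beacon at distance at least $\eta$ from the affine hulls of all terminal quadruples. Let $m$ be the marked point of this beacon. We realize the descent by vertices of $Z$.

Put $z_0=u$. For each point $h$ of the first or second cuts, put $\sigma_h=+1$ or $\sigma_h=-1$ respectively. Choose a vertex $h$ of that color, adjacent to $z_0,\dots,z_4$, with the patterns
\begin{equation}\label{first}
hz_az_b:\quad x\mapsto\sigma_h[h,z_a,z_b,x,m]\qquad(a<b).
\end{equation}
Lemma~\ref{model} applies: for $a<b<c$, the sign of $hz_az_b$ at $z_c$ is opposite to that of $hz_az_c$ at $z_b$. We give all these vertices $h$ the same label.

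Next let $w$ be a point of the third cut of $(u;v,v',z_i,z_j)$. For $h\in\{v,v'\}$ and $z\in\{z_i,z_j\}$, put $\delta(h,z)=\sigma_h[h,u,z,w,m]$. By~\eqref{first}, this is the sign of $huz$ at $w$. We prescribe the following patterns:
\[
\begin{array}{ll}
huw: & x\mapsto\sigma_h[h,u,x,w,m];\\[2pt]
hzw: & x\mapsto\sigma_h[h,x,z,w,m];\\[2pt]
uzw: & \text{the sign $-\delta(h,z)$ at $h$, for $h=v$ and $h=v'$};\\[2pt]
z_iz_jw: & \text{at $u$, the sign opposite to that of $uz_iz_j$ at $w$}.
\end{array}
\]
The pattern of $vv'w$ is arbitrary. We check the hypothesis of Lemma~\ref{model} for $S=\{u,v,v',z_i,z_j\}$.
\begin{itemize}
\item The quadruple $\{u,z,h,w\}$ has the sign $\delta(h,z)$ on its three faces containing $h$, and the opposite sign on $uzw$.
\item In $\{h,z_i,z_j,w\}$, the faces $hz_iw$ and $hz_jw$ have opposite signs.
\item The quadruple $\{u,z_i,z_j,w\}$ is admissible by the last prescription.
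\item The remaining quadruples contain both $v$ and $v'$, which have the same label.
\end{itemize}
So there is such a vertex $w$, adjacent to all of $S$. Each $\{u,z,h,w\}$ is then a good tetrahedron.

The given star and its offspring of the first two generations are blocked by their cuts. An offspring of the third generation has the form $(u;v,v',w,z)$. Let $y$ be a neighbor of $u$ whose color is an endpoint of the beacon. Take the rows $uv,uv'$ and the columns $zw,uy$. For $h\in\{v,v'\}$ the beacon misses $\aff(u,z,w,h)$, so
\begin{align*}
\chi(uz,uw,uh,zw)&=-\sigma_h[h,u,z,w,m],\\
\chi(uz,uw,uh,uy)&=[u,z,w,h,y]=-[h,u,z,w,m].
\end{align*}
The product of the four signs is $\sigma_v\sigma_{v'}=-1$, so the star is blocked. Two supports lie in the good tetrahedra $\{u,z,h,w\}$. The other two are the stars $(u;z,w,h,y)$, which are good.
\end{proof}

By Lemmas~\ref{colors} and~\ref{model}, $Z$ has a good star whose leaves all have the same label, and so are pairwise nonadjacent. To {\it freeze} an independent quadruple of elements of a framework, we start a new graph on it by a step (S), and complete this graph by steps (V) to a copy of $Z$ in which the initial star is this good star. This is possible because an affine map can send any five affinely independent points to any other five. The new graph shares no triangle with the old ones, so an admissible system remains admissible. The quadruple now belongs to a locked family.

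\begin{proof}[Proof of Theorem~\ref{freezing}]
Realize $\chi$ by $n$ disjoint edges in generic position, and freeze each of the $\binom n4$ quadruples. Let $\widehat\chi$ be an associated chirotope. The theorem follows from Proposition~\ref{lockprop} and Lemma~\ref{locked}.
\end{proof}

\section{Simulation of Boolean formulas}\label{simulation}

The {\it solution graph} of a Boolean formula has its satisfying assignments as vertices. Two of them are adjacent if they differ in one variable.

\begin{theorem}[Gopalan, Kolaitis, Maneva and Papadimitriou~\cite{GKMP}]\label{sat}
Deciding whether two satisfying assignments of a $3$-CNF formula lie in the same component of its solution graph is PSPACE-complete. For every even $k$ there is a $3$-CNF formula with $k$ variables and $O(k^2)$ clauses whose solution graph is a path of length at least $2^{k/2}$.
\end{theorem}

Let $\Phi$ be a $3$-CNF formula with $k$ variables. We may assume that each clause has three literals, possibly repeated, and that no clause contains a literal and its negation. We may also assume that the negation of every occurring literal occurs. Indeed, otherwise we set that literal to true and delete its clauses. Repeating this does not affect connectivity, and it decreases the distance between two assignments by at most $2k$.

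\subsection{The framework of a formula}
We say that three apexes {\it surround} a triangle $T$ if their images positively span the quotient of $\R^4$ by the plane of $T$. A half-space of $T$ can then give them any three signs that are not all equal. We build a graph $\Gamma$ from three kinds of pieces.

\smallskip
{\it Clauses.} Each clause has its own triangle. In the quotient plane of this triangle we fix three narrow sectors, at mutual angles of $120^\circ$ in some coordinates, one for each occurrence of a literal in the clause. All apexes will lie in these sectors, so any three apexes from different sectors surround the triangle. The half-space can be positive on one sector and negative on the other two. It can be rotated from one sector to a second while staying negative on the third.

\smallskip
{\it Wires.} Consider two occurrences of complementary literals, in clauses with triangles $x_1x_2x_3$ and $x_7x_8x_9$. Add new vertices $x_4,x_5,x_6$, with $x_4$ in the sector of the first occurrence and $x_6$ in that of the second. Join $x_i$ to $x_j$ when $|i-j|\leq3$. This creates the six tetrahedra $K_i=\{x_i,\dots,x_{i+3}\}$. Put
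\[
a_i=s(x_ix_{i+1}x_{i+2},\,x_{i+3}),\qquad b_i=s(x_{i+1}x_{i+2}x_{i+3},\,x_i).
\]
The signs $a_1$ and $b_6$ belong to the two clause triangles. We call them the {\it ends} of the wire. The other two faces of each $K_i$ are declared {\it constant}.

For $1\leq i\leq5$, give the triangle $K_i\cap K_{i+1}$ a third apex $z_i$, a new vertex such that $x_i,x_{i+4},z_i$ surround it. The three faces containing $z_i$ are also declared constant. We make one such wire for every pair of complementary occurrences.

\smallskip
{\it Constants.} Each constant face $F$ has so far a single apex $z$. By Steps 1 and 3 of Proposition~\ref{lockprop}, $Z$ has a good tetrahedron $F_0\cup\{z_0\}$ with an ordinary face $F_0$ such that $s(F_0,z_0)=+1$. Glue a copy of $Z$ to $\Gamma$ by identifying $F_0$ with $F$, using an affine map that sends the color of $z_0$ to the point $z$. No other vertices are identified. Then $s(F,z)=+1$, and the guards of $F$ lie on the same side of $\aff(F,z)$.

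\smallskip
This completes $\Gamma$. Its only tetrahedra are those just listed and those inside the copies. Finally, we freeze every independent quadruple of edges of $\Gamma$.

The framework has polynomial size and can be computed in polynomial time. To see this, note that the vertices are placed in a bounded number of rounds. Each vertex must lie within a tolerance $2^{-\mathrm{poly}}$ of a rational target, computed from boundedly many points of earlier rounds, and must avoid polynomially many hyperplanes. It suffices to try polynomially many points on a small arc of the moment curve at the target. The numbers $t_i$ and the forms $\varphi_T$ are chosen in the same way. Each $y_H$ is obtained from a linear system with at most six unknowns.

\subsection{From assignments to chirotopes}
From now on, the half-spaces of the copies of $Z$, and in particular those of the constant faces, stay fixed. We always give $K_i\cap K_{i+1}$ the sign $-1$ at $z_i$. The conditions on a wire then read as follows:
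\begin{equation}\label{wire}
(a_i,b_i)\neq(+1,+1),\qquad (b_i,a_{i+1})\neq(-1,-1).
\end{equation}
The first is the admissibility of $K_i$. The second says that the required half-space of $K_i\cap K_{i+1}$ exists.

A wire is {\it open on the left} if $b_1=\dots=b_6=-1$ and $a_2=\dots=a_6=+1$. In that state its end $a_1$ is unconstrained. A wire {\it open on the right} is defined symmetrically. When both ends are negative, we pass from the first state to the second by changing $b_1,a_2,b_2,\dots,b_5,a_6$ in this order. This never violates~\eqref{wire}.

Let $\alpha$ satisfy $\Phi$. Open each wire on the side of the literal that is true in $\alpha$. In each clause select a true occurrence, and make the half-space positive on its sector and negative on the other two. This system is admissible. Let $\chi_\alpha$ be an associated chirotope.

\begin{lemma}\label{complete}
If $\alpha$ and $\beta$ are in the same component of the solution graph, then $\chi_\alpha$ and $\chi_\beta$ are homotopic.
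\end{lemma}
\begin{proof}
By Proposition~\ref{rotation}, it suffices to connect the two systems through admissible systems, changing one sign at a time. In any clause we can pass from one true occurrence to another by rotating the half-space. Only ends of wires that are open on that side become positive during this rotation.

Now let $\alpha$ and $\beta$ differ in one variable. No clause contains both literals of this variable, so each clause has an occurrence that is true in both assignments. Select these occurrences. All wires of the variable then have two negative ends, and we open them on the other side, one after another.
\end{proof}

\subsection{From chirotopes to assignments}
Let $\psi$ be any chirotope homotopic to $\chi_\alpha$. Order the vertices of each tetrahedron of $\Gamma$ once and for all, and define signs $s_\psi(T,z)$ by the formulas~\eqref{cycle}, with $\psi$ in place of $\chi$. Each of these is a value $\psi(uv,uw,tz,vw)$, where $T=uvw$ and $t\in T$. Different pairs $(T,z)$ use different quadruples, so a mutation changes at most one of these signs.

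\begin{lemma}\label{constraints}
The signs $s_\psi$ have the following properties:
\begin{enumerate}
\item each constant face has the sign $+1$ at its original apex;
\item the four signs of a tetrahedron are not all equal;
\item the signs of a triangle at three apexes that surround it are not all equal.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition~\ref{lockprop}, the families $\B$ of all the copies form a locked family in $\chi_\alpha$. It contains every independent quadruple of edges of $\Gamma$. A constant face together with an edge to its original apex is blocked by its guards, exactly as in Step 2 of that proposition, with supports in this family. So we may add these quadruples to the family. Lemma~\ref{locked} now gives (1). It also shows that $\psi$ is the sign of the determinant on independent quadruples of edges of $\Gamma$.

For (2), let $abcd$ be the tetrahedron, and let $f$ be an edge of $\Gamma$ with exactly one endpoint in it. The determinant of $(ab,cd,x,f)$ has the same nonzero value for $x=ac,ad,bd,bc$. In a planar realization of the contraction of $\psi$ by $ab,cd$, these four vectors therefore lie in an open half-plane, where they are linearly ordered by angle. The four signs~\eqref{cycle} compare them along a cycle, so they cannot all be equal.

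For (3), let $T=uvw$ and contract $\psi$ by $uv,uw$. The three edges leading to the apexes have the same mutual signs as their images in the quotient plane. So they positively span the plane of any realization, and they cannot all lie on the same side of the vector of $vw$.
\end{proof}

\begin{lemma}\label{sound}
If $\chi_\alpha$ and $\chi_\beta$ are joined by $\ell$ mutations, then $\alpha$ and $\beta$ are at distance at most $(\ell+1)k$ in the solution graph. Moreover, $\alpha$ and $\beta$ are in the same component as soon as $\chi_\alpha$ is homotopic to a reorientation of $\pm\chi_\beta$.
\end{lemma}
\begin{proof}
Let $\psi$ be homotopic to $\chi_\alpha$. By Lemma~\ref{constraints}, the signs $s_\psi$ are $-1$ at the apexes $z_i$, and hence they satisfy~\eqref{wire}. Along a wire, $a_1=+1$ forces successively $b_1=-1$, $a_2=+1$, \dots, $b_6=-1$. So no wire has two positive ends.

Say that $\psi$ {\it claims} an occurrence if all apexes in its sector have the sign $+1$. Every sector contains an apex. By Lemma~\ref{constraints}(3), some occurrence is claimed in each clause. Because of the wires, no two complementary occurrences are claimed. The assignments that make all claimed literals true therefore form a nonempty subcube $Q(\psi)$, and all of them satisfy $\Phi$.

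A mutation adds or removes at most one claimed occurrence. So the subcubes of consecutive chirotopes are nested. As $\alpha\in Q(\chi_\alpha)$ and $\beta\in Q(\chi_\beta)$, the first statement follows.

Now let $\psi$ be obtained from $\pm\chi_\beta$ by reorienting a set $A$. Both $\psi$ and $\chi_\beta$ are the sign of the determinant on independent quadruples of edges of $\Gamma$. A flat has at most six elements, so any two edges of $\Gamma$ are completed to independent quadruples by the same three edges. Hence $A$ contains either all edges of $\Gamma$ or none of them. In both cases the reorientation changes no sign on $\Gamma$, since the rank is even. Thus $\psi$ and $\chi_\beta$ agree on all quadruples of edges of $\Gamma$, and $\beta\in Q(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For fixed $r$ a chirotope has polynomial size, and the axiom can be checked in polynomial time. So a sequence of mutations, and a reorientation, can be guessed in polynomial space. By Savitch's theorem both problems are in PSPACE.

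For $r=4$, hardness follows from Theorem~\ref{sat} and Lemmas~\ref{complete} and~\ref{sound}. For $r>4$, apply Lemma~\ref{lifting} $r-4$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{distance}]
Take the formula of Theorem~\ref{sat} whose solution graph is a long path, and let $\alpha,\beta$ be the endpoints of this path. The chirotopes $\chi_\alpha$ and $\chi_\beta$ have $k^{O(1)}$ elements. They are homotopic by Lemma~\ref{complete}, and their distance is at least $2^{k/2}/k-3$ by Lemma~\ref{sound}. Adding disjoint edges to the framework gives the same bound for every larger number of elements. Lemma~\ref{lifting} then raises the rank.
\end{proof}

\section{Conclusion and open problems}\label{conclusion}

The homotopy problem is trivial for pseudolines and for double pseudolines, and it is PSPACE-complete in every fixed dimension from three on. We mention four questions that our method does not answer.

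The component of the realizable chirotopes is the one explored by enumeration algorithms based on mutations. Is membership in it PSPACE-complete? Is its diameter exponential? Our chirotopes lie outside this component, because their locked families are never released.

We have worked with indexed arrangements, oriented or not. Does Theorem~\ref{main} remain true if the elements may also be permuted?

The graph $Z$ is enormous, whereas mutation graphs are connected for $n\leq9$~\cite{KM}. What is the smallest chirotope of rank $4$ with a nonempty locked family?

Finally, our chirotopes have many simplicial cells. Gu and Knauer~\cite{GK} constructed an oriented matroid of rank $7$ that has none. Is there a chirotope of rank $4$ in which the family of all quadruples is locked, that is, a simple arrangement of pseudoplanes without a tetrahedral cell?

\end{document}
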